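\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Compressible flows below the exponent $3/2$]{A priori bounds and weak solutions for the compressible Navier-Stokes equations below the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the isentropic Navier-Stokes equations in a bounded three dimensional domain, with pressure $\rho^\gamma$ and arbitrary data of finite energy. We show that global weak solutions exist for every $\gamma>1$ when the data are axially symmetric, with swirl allowed and the axis included. We also show that they exist for every $\gamma>4/3$ with no symmetry at all, by means of the local a priori bound
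\[
\iint_{\{\rho>k\}}\rho^\gamma\,dxdt\le Ck^{-1/6}.
\]
The theory of Lions and Feireisl needs $\gamma>3/2$. The new range contains the exponent $7/5$ of air.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct large weak solutions for a viscous gas whose adiabatic exponent is too small for the energy to prevent concentration. We begin with the equations. Let $\Omega\subset\R^3$ be a bounded smooth domain, $T>0$ and $Q=\Omega\times(0,T)$. The density $\rho\ge0$ and the velocity $u$ satisfy
\begin{equation}\label{ns}
\begin{cases}
\partial_t\rho+\Div(\rho u)=0,\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P=\Div S,
\end{cases}
\end{equation}
where $S=\mu(\nabla u+\nabla u^T)+\lambda(\Div u)I$ with constants $\mu>0$, $2\mu+3\lambda\ge0$. The pressure of an isentropic gas is $P=\rho^\gamma$, $\gamma>1$. We impose $u=0$ on $\partial\Omega$ and $(\rho,\rho u)=(\rho_0,m_0)$ at $t=0$. The data have finite energy if $\rho_0\ge0$, $m_0=0$ where $\rho_0=0$, and
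\[
E_0=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+\frac{\rho_0^\gamma}{\gamma-1}\Big)dx<\infty .
\]

All functions on $\Omega$ are extended by zero. A \emph{weak solution} is a pair $\rho\in L^\infty(0,T;L^\gamma(\Omega))$, $u\in L^2(0,T;H^1_0(\Omega))$ with the following three properties. First,
\begin{equation}\label{ren}
\iint\Big[b(\rho)(\partial_t\varphi+u\cdot\nabla\varphi)-(\rho b'(\rho)-b(\rho))\varphi\Div u\Big]+\int b(\rho_0)\varphi(\cdot,0)=0
\end{equation}
for all $\varphi\in C_c^\infty(\R^3\times[0,T))$ and all $b\in C^1([0,\infty))$ whose derivative is constant for large arguments. Second,
\begin{equation}\label{mom}
\iint\Big[\rho u\cdot\partial_t\varphi+\rho u\otimes u:\nabla\varphi+P\Div\varphi-S:\nabla\varphi\Big]+\int m_0\cdot\varphi(\cdot,0)=0
\end{equation}
for all $\varphi\in C_c^\infty(\Omega\times[0,T);\R^3)$. Third, for almost every $t$,
\begin{equation}\label{energy}
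\int_\Omega\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Big)(x,t)\,dx+\int_0^t\!\!\int_\Omega S:\nabla u\le E_0 .
\end{equation}

P.-L. Lions \cite{L} proved that weak solutions exist if $\gamma\ge9/5$. E. Feireisl, A. Novotn\'y and H. Petzeltov\'a \cite{FNP} extended this to $\gamma>3/2$. Existence for smaller $\gamma$ is a long-standing problem, and it concerns every ideal gas other than the monatomic ones. The obstacle is the term $\rho u\otimes u$. Since $H^1\subset L^6$, the energy keeps this term from concentrating only if $\rho$ is better than $L^{3/2}$.

The axially symmetric problem has also been incomplete. S. Jiang and P. Zhang \cite{JZ2} treated flows without swirl for $\gamma>1$, in a formulation that restricts the test functions at the axis. W. Weigant and P. I. Plotnikov \cite{WP} obtained rotationally symmetric weak solutions for $\gamma$ above a threshold $\gamma^*\in(1,4/3)$.

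We write $x'=(x_1,x_2,0)$ and $r=|x'|$. A domain, a function $\rho$ or a vector field $u$ is called axially symmetric if $O\Omega=\Omega$, $\rho(Ox)=\rho(x)$ or $u(Ox)=Ou(x)$ for all rotations $O$ about the $x_3$ axis. No condition is put on the swirl, and $\Omega$ may meet the axis. Our main result is the following.

\begin{theorem}\label{main}
Let $(\rho_0,m_0)$ have finite energy, and let $P=\rho^\gamma$.

(a) If $\Omega$, $\rho_0$, $m_0$ are axially symmetric and $\gamma>1$, then \eqref{ns} has an axially symmetric weak solution.

(b) If $\gamma>4/3$, then \eqref{ns} has a weak solution, with no assumption of symmetry.
\end{theorem}

Part (a) covers the whole isentropic range. As far as we know, part (b) is the first existence theorem for general large data in three dimensions with $\gamma<3/2$.

Two a priori bounds lie behind the theorem. In both of them, $\rho\ge0$, $P\ge0$ and $u\in L^2(0,T;H^1_0(\Omega))$ solve \eqref{ns} in $\mathcal D'(Q)$, and
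\begin{equation}\label{E}
\esssup_{0<t<T}\int_\Omega(\rho+\rho|u|^2+P)\,dx+\iint_Q|\nabla u|^2\le E .
\end{equation}
For a compact set $K\subset\Omega$ we put $K_T=K\times(0,T)$.

\begin{theorem}\label{axial}
Assume \eqref{E}, that $\Omega$ and $u$ are axially symmetric, and that $P\ge\rho^\gamma$ with $1<\gamma\le2$. Then for every compact $K\subset\Omega$,
\[
\iint_{K_T}(\rho|u|^2)^\kappa\le C,\qquad \kappa=1+\frac{\gamma-1}{3(\gamma+1)},
\]
where $C$ depends only on $E,K,\Omega,T,\mu,\lambda,\gamma$.
\end{theorem}

\begin{theorem}\label{density}
Assume \eqref{E}. Then for every compact $K\subset\Omega$ and every $k\ge1$,
\[
\iint_{K_T\cap\{\rho>k\}}P\le Ck^{-1/6},
\]
where $C$ depends only on $E,K,\Omega,T,\mu,\lambda$. In particular, if $P\ge\rho^\gamma$, then $\rho$ is bounded in $L^p(K_T)$ for each $p<\gamma+1/6$.
\end{theorem}

\begin{remark}
The classical pressure estimate \cite{L,FNP} gains the exponent $2\gamma/3-1$ over $\gamma$. That gain disappears at $\gamma=3/2$ and is less than $1/6$ for $\gamma<7/4$. We do not claim that $1/6$ is optimal. Our arguments do not reach $1<\gamma\le4/3$ without symmetry, nor the isothermal case $\gamma=1$.
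\end{remark}

Several other works are related. Spherically symmetric solutions were constructed for $\gamma>1$ in \cite{JZ1}. In two dimensions, Plotnikov and Weigant \cite{PW} reached $\gamma=1$ by estimating the Radon transform of the density. X. Hu \cite{H} studied the size of the set on which kinetic energy can concentrate in three dimensions. For the compressible Euler equations, D. Serre \cite{S} proved that $\rho^{1/3}P$ is integrable. His argument needs the space-time tensor of mass and momentum to be nonnegative, and viscosity destroys this property.

The proof has three ingredients. The first is the dimension reduction of Z. Lei, E. A. Navas and Q. S. Zhang \cite{LNZ}, devised for incompressible flows. On a dyadic ring around the axis, a symmetric field obeys the two dimensional Sobolev inequality, at the price of a power of $r$. We pay that price with a weighted pressure estimate of the kind found in \cite{JZ2}. The resulting bound is not integrable in time, but interpolation with the energy repairs this and gives Theorem \ref{axial}.

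The weighted estimate comes from testing \eqref{ns} with the gradient of a convex function that is singular on the axis. The second ingredient replaces this function when there is no axis. Following Serre, we let a Monge-Amp\`ere equation place the curvature where the gas is dense. The new point is to modify that equation so that the spatial Hessian is also bounded from above. The viscous term can then be estimated, and Theorem \ref{density} follows.

The third ingredient is the compactness method of Lions and Feireisl \cite{L,FNP}. We give it in full, because our exponents lie outside the published statements.

Constants $C$ may change at each occurrence. Sections 2 and 3 contain the proofs of Theorems \ref{axial} and \ref{density}. Theorem \ref{main} is proved in Section 4. The approximate solutions are described in the appendix.

\section{A priori bound for the kinetic energy near the axis}

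We start with an inequality that needs no symmetry and is used again in Section 3. Points of $\R^4$ are written $z=(t,x)$. For a field $\Phi=(\Phi_0,\Phi')$ with values in $\R\times\R^3$, let $M=D_z\Phi$ be its $4\times4$ Jacobian matrix and $M'=D_x\Phi'$ the spatial block. Let $\Pi$ be the projection $(t,x)\mapsto(0,x)$, and set
\begin{equation}\label{A}
A=\rho\,(1,u)\otimes(1,u)+P\,\Pi .
\end{equation}
This matrix is nonnegative, and $\det A=\rho P^3$. Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on $K$.

\begin{lemma}\label{virial}
Assume \eqref{E}. Let $\Phi$ be smooth on $[0,T]\times\ol\Omega$, with $M$ symmetric and nonnegative. Then $A:M\ge P\tr M'\ge0$, and
\[
\iint_Q\chi\,A:M\le C\big(\|\Phi\|_{L^\infty(Q)}+\|\chi M'\|_{L^2(Q)}\big).
\]
\end{lemma}

\begin{proof}
The first claim is clear from \eqref{A}. Take $\eta\in C_c^\infty(0,T)$ with $0\le\eta\le1$ and $\int|\eta'|\le2$. Test the first equation of \eqref{ns} with $\eta\chi\Phi_0$, test the second with $\eta\chi\Phi'$, and add. The terms in which $\Phi$ is differentiated are
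\[
\iint_Q\eta\chi\,(A:M-S:M').
\]
The remaining terms are at most
\[
C\|\Phi\|_{\infty}\Big(\esssup_t\int_\Omega\rho(1+|u|)+\iint_Q\big(\rho|u|+\rho|u|^2+P+|S|\big)\Big).
\]
Use \eqref{E}, apply the Cauchy-Schwarz inequality to $S:\chi M'$, and let $\eta\to1$.
\end{proof}

Next comes the dimension reduction. We write $\dot H^1=\{f\in L^6(\R^3):\nabla f\in L^2\}$.

\begin{lemma}\label{reduction}
Let $6\le q<\infty$. If $v\in\dot H^1$ is an axially symmetric vector field, then
\[
\|r^{\frac12-\frac3q}v\|_{L^q(\R^3)}\le C_q\|\nabla v\|_{L^2(\R^3)} .
\]
\end{lemma}

\begin{proof}
The function $f=|v|$ depends only on $(r,x_3)$. For integers $j,l$ consider the ring
\[
D_{jl}=\{2^j\le r<2^{j+1},\ 2^jl\le x_3<2^j(l+1)\}.
\]
On $D_{00}$, integrals of symmetric functions are comparable to integrals in $dr\,dx_3$ over a unit square. The two dimensional Sobolev inequality, followed by a dilation and a vertical translation, gives
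\[
\|r^{\frac12-\frac3q}f\|_{L^q(D_{jl})}\le C_q\big(\|\nabla f\|_{L^2(D_{jl})}+\|f\|_{L^6(D_{jl})}\big).
\]
Raise this to the power $q\ge6$, sum over $j,l$, and use $\|f\|_6\le C\|\nabla f\|_2$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{axial}.} Set
\[
a=2-\gamma\in[0,1),\qquad q=\frac{3\gamma}{\gamma-1}\ge6,\qquad s=\frac{3\gamma}{2\gamma+1}>1 .
\]
Then $1-6/q=a/\gamma$ and $1/s=1/\gamma+2/q$.

\textbf{Step 1: the weighted pressure.} Apply Lemma \ref{virial} with $\Phi_0=0$ and $\Phi'=(r^2+\eps^2)^{-a/2}x'$, $0<\eps<1$. This field is bounded uniformly in $\eps$. The matrix $M'$ is symmetric, with eigenvalues
\[
0,\qquad (r^2+\eps^2)^{-a/2},\qquad (r^2+\eps^2)^{-a/2}\Big(1-\frac{ar^2}{r^2+\eps^2}\Big).
\]
They lie between $0$ and $r^{-a}$, and $r^{-a}\in L^2(\Omega)$ because $a<1$. Letting $\eps\to0$ we find
\begin{equation}\label{weighted}
\int_0^TW(t)\,dt\le C,\qquad W(t):=\int_Kr^{-a}\rho^\gamma\,dx .
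\end{equation}

\textbf{Step 2: interpolation.} Put $e=\rho|u|^2$ and $D(t)=\|\nabla u(t)\|_2^2$. By H\"older's inequality and Lemma \ref{reduction},
\[
\|e(t)\|_{L^s(K)}\le\|r^{-a/\gamma}\rho\|_{L^\gamma(K)}\,\|r^{a/(2\gamma)}u\|_{L^q}^2\le CW(t)^{1/\gamma}D(t).
\]
We have $1<\kappa<s$ and $(\kappa-1)s/(s-1)=\gamma/(\gamma+1)$. Since $\|e(t)\|_1\le E$, interpolation between $L^1$ and $L^s$ yields
\[
\int_Ke^\kappa\,dx\le C\|e(t)\|_{L^s(K)}^{\frac{\gamma}{\gamma+1}}\le CW^{\frac1{\gamma+1}}D^{\frac{\gamma}{\gamma+1}}\le C(W+D).
\]
The right side is integrable in time by \eqref{weighted} and \eqref{E}. \qed

\section{A priori bound for the density}

In this section we prove Theorem \ref{density}. The test field is built in Step 1, inserted in the equations in Step 2, and adapted to the set $\{\rho>k\}$ in Step 3.

We use the following theorem of Caffarelli, Nirenberg and Spruck \cite[Theorem 7.1]{CNS}. Let $\cE\subset\R^n$ be a smooth, bounded, uniformly convex domain, and let $\psi(y,\xi)$ be smooth and positive on $\ol\cE\times\R^n$. If the problem
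\[
\det D^2\vartheta=\psi(y,\nabla\vartheta)\ \text{ in }\cE,\qquad\vartheta=0\ \text{ on }\partial\cE
\]
has a smooth strictly convex subsolution that vanishes on $\partial\cE$, then it has a solution $\vartheta\in C^\infty(\ol\cE)$ with $D^2\vartheta>0$. If $\cE$ is an ellipsoid and $\psi$ is bounded, a large multiple of the quadratic polynomial defining $\cE$ is such a subsolution.

\medskip
\noindent\textbf{Step 1: a test field with bounded spatial derivative.}

\begin{lemma}\label{field}
Let $R>0$ and $N\ge1$. Let $f\in C^\infty(\R^4)$ be positive and bounded, with $\int f\le2N$. Then there is a smooth field $\Phi$ near $\{|z|\le R\}$ such that $M=D_z\Phi$ is symmetric and positive definite, and
\begin{gather}
|\Phi_0|\le4N,\qquad|\Phi'|\le4,\qquad M'\le N^2I,\label{f1}\\
\det M=f\,\det(I-N^{-2}M').\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
Let $L=2(R+5)$ and
\[
\cE=\{y=(y_0,y')\in\R\times\R^3:\ y_0^2+N^{-2}|y'|^2<L^2\}.
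\]
By the theorem just quoted, there is $\vartheta\in C^\infty(\ol\cE)$ with $D^2\vartheta>0$, $\vartheta=0$ on $\partial\cE$, and
\begin{equation}\label{MA}
\det D^2\vartheta(y)=f(G(y)),\qquad G(y):=y+N^{-2}\,\Pi\nabla\vartheta(y).
\end{equation}
The map $G$ preserves $y_0$. On each slice $y_0=\text{const}$ it is the gradient of the strictly convex function $|y'|^2/2+N^{-2}\vartheta$. Hence $G$ is a diffeomorphism of $\cE$ onto its image, and
\[
\det DG=\det(I+N^{-2}D^2_{y'}\vartheta)\ge1 .
\]
It follows that
\begin{equation}\label{mass}
|\nabla\vartheta(\cE)|=\int_\cE\det D^2\vartheta\le\int_\cE f(G)\det DG\le2N .
\end{equation}

Let $\vartheta(y^*)=-h$ be the minimum of $\vartheta$. Suppose that $\xi_0^2+N^2|\xi'|^2<(h/2L)^2$. Then $|\xi\cdot(y-y^*)|<h$ on $\ol\cE$. So $\vartheta(y)-\xi\cdot(y-y^*)$ has an interior minimum, and $\xi\in\nabla\vartheta(\cE)$. Comparing volumes with \eqref{mass} we get
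\[
\frac{\pi^2}{2}\Big(\frac h{2L}\Big)^4N^{-3}\le2N,
\]
and therefore $h\le2LN$. From a point of $\frac12\cE$ one can move a distance $L/2$ in time, or $LN/2$ in any spatial direction, without leaving $\cE$. Convexity and $-h\le\vartheta\le0$ thus give
\begin{equation}\label{grad}
|\partial_{y_0}\vartheta|\le4N,\qquad|\nabla_{y'}\vartheta|\le4\qquad\text{in }\tfrac12\cE .
\end{equation}

Let $|(t,x)|\le R$. The closed ball $\{(t,y'):|y'-x|\le4\}$ lies in $\frac12\cE$. By \eqref{grad}, the map $y'\mapsto x-N^{-2}\nabla_{y'}\vartheta(t,y')$ sends this ball to itself, so it has a fixed point. Thus the open set $G(\frac12\cE)$ contains $\{|z|\le R\}$. On this open set define
\[
\Phi=\nabla\vartheta\circ G^{-1}.
\]
(This is the gradient of the Moreau envelope of $\vartheta$ in the spatial variables.) The first two bounds in \eqref{f1} follow from \eqref{grad}.

Write $H=D^2\vartheta(G^{-1}(z))$. By \eqref{MA}, $\det H=f(z)$. The chain rule gives $M=H(I+N^{-2}\Pi H)^{-1}$, that is,
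\begin{equation}\label{inverse}
M^{-1}=H^{-1}+N^{-2}\Pi .
\end{equation}
So $M$ is symmetric and positive definite. If $\xi$ is a spatial unit vector and $v=M\xi$, then
\[
\xi\cdot M\xi=v\cdot M^{-1}v\ge N^{-2}|\Pi v|^2\ge N^{-2}(\xi\cdot M\xi)^2 .
\]
Hence $M'\le N^2I$. Finally, \eqref{inverse} gives $MH^{-1}=I-N^{-2}M\Pi$. The first column of $M\Pi$ vanishes, so taking determinants proves \eqref{f2}.
\end{proof}

\noindent\textbf{Step 2: testing the equations.} Choose $R$ so that $[0,T]\times\ol\Omega\subset\{|z|\le R\}$, and let $\Phi$ be given by Lemma \ref{field}. Since $0\le M'\le N^2I$ and $\tr M'=\Div_x\Phi'$,
\[
\iint_Q\chi^2|M'|^2\le N^2\iint_Q\chi\Div_x\Phi'=-N^2\iint_Q\nabla\chi\cdot\Phi'\le CN^2 .
\]
Lemma \ref{virial} therefore gives
\begin{equation}\label{upper}
\iint_{K_T}A:M\le CN .
\end{equation}

We now bound the integrand from below. At a point where $M'$ has an eigenvalue at least $N^2/2$, we have $A:M\ge P\tr M'\ge N^2P/2$. At any other point, \eqref{f2} gives $\det M\ge f/8$. The arithmetic-geometric mean inequality for the eigenvalues of $M^{1/2}AM^{1/2}$ then shows that
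\[
A:M\ge4(\det A\,\det M)^{1/4}\ge(\rho P^3f)^{1/4}.
\]
Together with \eqref{upper}, this proves
\begin{equation}\label{key}
\iint_{K_T}\min\Big\{\tfrac12N^2P,\ (\rho P^3f)^{1/4}\Big\}\le CN,
\end{equation}
with $C$ independent of $f$ and $N$.

The inequality \eqref{key} holds for every nonnegative $f\in L^1(\R^4)$ with $\int f\le N$. To see this, mollify $f$, add a small multiple of a Gaussian, and apply Fatou's lemma.

\medskip
\noindent\textbf{Step 3: the choice of $f$.} Let $B=K_T\cap\{\rho>k\}$ and $J=\iint_BP$. We may assume $J>0$. Take $f=NJ^{-1}P\,\mathbf 1_B$. On $B$ we have $(\rho P^3f)^{1/4}\ge(kN/J)^{1/4}P$, so \eqref{key} becomes
\[
J\min\Big\{\tfrac12N^2,\ (kN/J)^{1/4}\Big\}\le CN .
\]
Hence either $J\le CN^{-1}$ or $J\le CNk^{-1/3}$. The choice $N=k^{1/6}$ gives $J\le Ck^{-1/6}$ in both cases.

Summing over $k=2^j$ shows that $\iint_{K_T}\rho^\theta P\le C_\theta$ for $0\le\theta<1/6$. This gives the last assertion of Theorem \ref{density}. \qed

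\section{Passage to the limit, proof of Theorem \ref{main}}

Let $(\rho_n,u_n)$ be the approximate solutions of the appendix. They are axially symmetric if the domain and the data are. Their pressures are $P_n=\rho_n^\gamma+\delta_n\rho_n^\beta$ with $\delta_n\to0$, and \eqref{E} holds uniformly in $n$. Write $m_n=\rho_nu_n$ and $\nu=2\mu+\lambda>0$. Symmetry is preserved by weak limits, so it suffices to treat two cases.

\smallskip
\emph{Case A:} $\gamma>4/3$. Put $\Omega'=\Omega$ and $q=6$, and fix $p\in(3/2,\gamma+1/6)$.

\emph{Case B:} $1<\gamma\le4/3$, with axial symmetry. Put $\Omega'=\Omega\setminus\{r=0\}$, $q=3\gamma/(\gamma-1)$ and $p=\gamma$.

\smallskip
In both cases $1/p+2/q<1$, and $\rho_n$ is bounded in $L^p(K_T)$ for compact $K\subset\Omega$. In Case A this is Theorem \ref{density}. Call a vector field in $\dot H^1$ \emph{admissible} if we are in Case A, or if we are in Case B and the field is axially symmetric. By the Sobolev inequality or Lemma \ref{reduction}, admissible fields satisfy
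\begin{equation}\label{embed}
\|v\|_{L^q(K)}\le C_K\|\nabla v\|_2\qquad\text{for compact }K\subset\Omega'.
\end{equation}

\medskip
\noindent\textbf{Step 1: weak limits.} Let $\sigma=2p/(p+1)$, so that $q'<\sigma<2$, where $q'=q/(q-1)$. H\"older's inequality and \eqref{E} give
\[
\|\rho_n\|_{L^\sigma(K)}+\|m_n\|_{L^\sigma(K)}\le C\|\rho_n\|_{L^p(K)}^{1/2}.
\]
Thus, for compact $K\subset\Omega$,
\begin{equation}\label{sigma}
\rho_n\text{ and }m_n\text{ are bounded in }L^{2p}(0,T;L^\sigma(K)).
\end{equation}
Moreover, for some $\kappa>1$,
\begin{equation}\label{kin}
m_n\otimes u_n\text{ is bounded in }L^\kappa(K_T).
\end{equation}
In Case A this follows from \eqref{sigma} and \eqref{embed}, since $2p>2$ and $\sigma>q'$. In Case B it is Theorem \ref{axial}, and there $K$ may meet the axis.

By Theorem \ref{density}, $\rho_n^\gamma$ is uniformly integrable on $K_T$. The same theorem gives
\[
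\iint_{K_T}\delta_n\rho_n^\beta\le C\delta_nk^\beta+Ck^{-1/6}\qquad(k\ge1),
\]
so $\delta_n\rho_n^\beta\to0$ in $L^1(K_T)$.

Fix a smooth, concave, nondecreasing function $T_1$ on $[0,\infty)$ with $T_1(s)=s$ for $s\le1$ and $T_1(s)=2$ for $s\ge3$. Put $T_k(s)=kT_1(s/k)$. Below, $b$ denotes any $T_k$ with $k$ or $1/k$ a positive integer.

Along a subsequence, $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1)$, and $\rho_n$ generates a Young measure $Y_{x,t}$ with mean $\rho$. We write $\ol F=\int F\,dY$. If $F$ is continuous and $|F(s)|\le C(1+s^\gamma)$, then $F(\rho_n)\rightharpoonup\ol F$ in $L^1(K_T)$. In particular $P_n\rightharpoonup\ol P:=\int s^\gamma\,dY$. We may also assume that $b(\rho_n)\Div u_n$ and $\rho_nb'(\rho_n)\Div u_n$ converge weakly in $L^2(Q)$. Their limits are again denoted by bars.

The sequences $\rho_n$, $b(\rho_n)$ and $m_n$ are bounded in $L^\infty(0,T;L^{2\gamma/(\gamma+1)}(\Omega))$. By the equations, their integrals against a fixed function in $C_c^\infty(\Omega)$ are equicontinuous in time. After a further extraction,
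\begin{equation}\label{slice}
\rho_n(t)\rightharpoonup\rho(t),\quad b(\rho_n)(t)\rightharpoonup\ol b(t),\quad m_n(t)\rightharpoonup m(t)
\end{equation}
in $L^{2\gamma/(\gamma+1)}(\Omega)$ for almost every $t$.

\medskip
\noindent\textbf{Step 2: products.}

\begin{lemma}\label{product}
Let $K\subset\Omega'$ be compact and $q'<s\le2$. Let $Z_n$ be supported in $K$ and bounded in $L^2(0,T;L^s)\cap L^\infty(0,T;L^1)$, and suppose that $Z_n(t)\to Z(t)$ in distributions for almost every $t$. Let $v_n$ be admissible fields with $v_n\rightharpoonup v$ in $L^2(0,T;\dot H^1)$. Then $\iint Z_n\cdot v_n\to\iint Z\cdot v$.
\end{lemma}

\begin{proof}
Let a superscript $\eps$ denote mollification in $x$ with an even kernel. We have $\|v_n-v_n^\eps\|_2\le C\eps\|\nabla v_n\|_2$. Interpolate this with \eqref{embed} on a neighborhood of $K$. Since $2\le s'<q$, we get
\[
\|v_n-v_n^\eps\|_{L^2(0,T;L^{s'}(K))}\le C\eps^\alpha
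\]
for some $\alpha>0$, and the same for $v$. For fixed $\eps$, $Z_n^\eps\to Z^\eps$ boundedly and almost everywhere, hence in $L^2$. Therefore
\[
\iint Z_n\cdot v_n^\eps=\iint Z_n^\eps\cdot v_n\to\iint Z\cdot v^\eps .
\]
Now let $\eps\to0$.
\end{proof}

By \eqref{sigma}, \eqref{slice} and the lemma,
\[
\rho_nu_n\to\rho u,\qquad b(\rho_n)u_n\to\ol b\,u,\qquad m_n\otimes u_n\to m\otimes u
\]
in $\mathcal D'(\Omega'\times(0,T))$. The set $\Omega\setminus\Omega'$ has measure zero, so $m=\rho u$. For the same reason, \eqref{kin} implies that $m_n\otimes u_n\rightharpoonup\rho u\otimes u$ in $L^\kappa(K_T)$ for every compact $K\subset\Omega$.

Consequently $(\rho,u)$ satisfies the continuity equation, and it satisfies \eqref{mom} with pressure $\ol P$. Also
\begin{equation}\label{bbar}
\partial_t\ol b+\Div(\ol b\,u)=-\ol{(\rho b'-b)\Div u}\quad\text{in }\R^3\times(0,T),
\end{equation}
with initial value $b(\rho_0)$. It remains to prove \eqref{ren} and $\ol P=\rho^\gamma$.

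\medskip
\noindent\textbf{Step 3: the effective viscous flux.} We claim that
\begin{equation}\label{flux}
\ol{b(\rho)\rho^\gamma}-\ol b\;\ol P=\nu\big(\,\ol{b(\rho)\Div u}-\ol b\Div u\big)\quad\text{a.e. in }Q .
\end{equation}
Take $\psi\in C_c^\infty(\Omega'\times(0,T))$. Take $\zeta\in C_c^\infty(\Omega')$ equal to $1$ on the spatial support of $\psi$, and axially symmetric in Case B. The function $b_n=\zeta b(\rho_n)$ solves $\partial_tb_n+\Div(b_nu_n)=h_n$, where
\[
h_n=b(\rho_n)u_n\cdot\nabla\zeta-\zeta\big(\rho_nb'(\rho_n)-b(\rho_n)\big)\Div u_n .
\]
This converges weakly in $L^2$ to some $h$. The limit $\zeta\ol b$ solves the same equation with $u$ and $h$.

Let $\cA=\nabla\Delta^{-1}$ and $\cR=\nabla^2\Delta^{-1}$ on $\R^3$. Then
\[
\partial_t\cA b_n=-\cR(b_nu_n)+\cA h_n ,
\]
and $\cA h_n$ is admissible. The field $\varphi=\psi\cA b_n$ is bounded and has bounded divergence. Its gradient lies in every $L^s$ with $s<\infty$, and $\partial_t\varphi\in L^2(0,T;L^q)$ by \eqref{embed}. In view of \eqref{sigma} and \eqref{kin}, mollification allows us to use it in \eqref{mom}. Since $\Div S=\nu\nabla\Div u-\mu\Curl\Curl u$, we obtain
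\begin{equation}\label{identity}
\iint\psi b_n(P_n-\nu\Div u_n)=-\iint F_n\cdot\cA b_n-\iint\psi m_n\cdot\cA h_n+\iint Z_n\cdot u_n ,
\end{equation}
where
\begin{align*}
F_n&=(\partial_t\psi+u_n\cdot\nabla\psi)m_n+(P_n-\nu\Div u_n)\nabla\psi-\mu\Curl u_n\times\nabla\psi,\\
Z_n&=b_n\,\cR(\psi m_n)-(\cR b_n)\,\psi m_n .
\end{align*}
The limit equations give the same identity for $\zeta\ol b$, $\ol P$, $m$, $u$ and $h$, with corresponding fields $F$ and $Z$. We show that each term on the right of \eqref{identity} converges to its counterpart.

For the first term, $F_n\rightharpoonup F$ in $L^1$. Also $\cA b_n\to\cA(\zeta\ol b)$ locally uniformly, because $\cA b_n$ is bounded in $L^\infty(0,T;W^{1,4}_{\rm loc})$ and its time derivative is bounded in $L^2_{\rm loc}$. The second term converges by Lemma \ref{product}.

For the third term we use \cite[Lemma 3.4]{FNP}. It states that if $f_n\rightharpoonup f$ in $L^{s_1}(\R^3)$ and $g_n\rightharpoonup g$ in $L^{s_2}(\R^3)$, with $1/s_1+1/s_2=1/s_3<1$ and $s_1,s_2<\infty$, then
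\[
f_n\cR_{ij}g_n-g_n\cR_{ij}f_n\rightharpoonup f\cR_{ij}g-g\cR_{ij}f\quad\text{in }L^{s_3}.
\]
With \eqref{slice} and the boundedness of $b_n$, it gives $Z_n(t)\to Z(t)$ in distributions for almost every $t$. The fields $Z_n$ are supported in the support of $\zeta$. By the Calder\'on-Zygmund inequality they are bounded in $L^\infty(0,T;L^1)$, and in $L^2(0,T;L^s)$ for every $s<\sigma$. So Lemma \ref{product} applies again.

Hence the left sides converge as well. Since $\psi$ is arbitrary, \eqref{flux} follows.

\medskip
\noindent\textbf{Step 4: renormalization.} For integers $k\ge1$ put
\[
w_k=\ol{T_k},\qquad O_k=\int|T_k(s)-T_k(\rho)|^{\gamma+1}\,dY(s).
\]
Jensen's inequality gives $w_k\le T_k(\rho)\le\rho$, $\ol P\ge\rho^\gamma$, and $|w_k-T_k(\rho)|^{\gamma+1}\le O_k$. Also $w_k\uparrow\rho$. Moreover,
\begin{align*}
O_k&\le\int(s^\gamma-\rho^\gamma)(T_k(s)-T_k(\rho))\,dY(s)\\
&=\ol{T_k(\rho)\rho^\gamma}-w_k\ol P+(\ol P-\rho^\gamma)(w_k-T_k(\rho))
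\le\ol{T_k(\rho)\rho^\gamma}-w_k\ol P .
\end{align*}
By \eqref{flux}, and because $\gamma+1>2$,
\[
\iint_QO_k\le\nu\lim_n\iint_Q(T_k(\rho_n)-w_k)\Div u_n\le C\Big(\iint_QO_k\Big)^{\frac1{\gamma+1}} .
\]
Thus $\iint_QO_k\le C$. It follows that, uniformly in $k$,
\begin{equation}\label{osc}
\limsup_n\|T_k(\rho_n)-w_k\|_{L^{\gamma+1}(Q)}+\|T_k(\rho)-w_k\|_{L^{\gamma+1}(Q)}\le C .
\end{equation}

Let $g_k$ be the right side of \eqref{bbar} for $b=T_k$. Let $\Theta\in C^1([0,\infty))$ satisfy $\Theta'=0$ on $[\ell,\infty)$. Since $w_k$ is bounded and $u\in L^2(0,T;H^1(\R^3))$, the commutator lemma of DiPerna and Lions \cite{DL} gives
\begin{equation}\label{Theta}
\partial_t\Theta(w_k)+\Div(\Theta(w_k)u)+\big(w_k\Theta'(w_k)-\Theta(w_k)\big)\Div u=\Theta'(w_k)g_k ,
\end{equation}
with initial value $\Theta(T_k(\rho_0))$. To include the initial value, extend $w_k$ by $T_k(\rho_0)$, and $u$, $g_k$ by zero, for $t<0$.

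We have $|sT_k'(s)-T_k(s)|\le2k\mathbf 1_{\{s>k\}}$. If $k\ge2\ell$, then $T_k(\rho_n)-w_k\ge k/2$ on the set $\{\rho_n>k,\ w_k\le\ell\}$. By \eqref{osc},
\[
\|\Theta'(w_k)g_k\|_{L^1}\le Ck\limsup_n|\{\rho_n>k,\ w_k\le\ell\}|^{1/2}\le Ck^{(1-\gamma)/2}.
\]
Letting $k\to\infty$ in \eqref{Theta} proves \eqref{ren} for $\Theta$. Adding a multiple of the continuity equation proves \eqref{ren} in general.

\medskip
\noindent\textbf{Step 5: strong convergence of the density.} For integers $k\ge2$ let
\[
\tau_k=T_k-T_{1/k},\qquad L_k(s)=s\int_0^s\tau_k(y)\,y^{-2}\,dy .
\]
The function $\tau_k$ is nondecreasing, vanishes near $0$, and is constant for large $s$. So $L_k$ may be used in \eqref{ren}, and $sL_k'-L_k=\tau_k$. Furthermore $L_k''=\tau_k'/s$ is nonnegative, is nondecreasing in $k$, and equals $1/s$ on $[3/k,k]$. Hence $d_k=\ol{L_k}-L_k(\rho)$ is nonnegative and nondecreasing in $k$.

Apply \eqref{ren} to $\rho_n$ and to $\rho$, with a test function equal to $T-t$ near $\ol\Omega$. Subtract and let $n\to\infty$. The initial terms cancel, and
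\[
\iint_Qd_k=\iint_Q(T-t)\big(\tau_k(\rho)\Div u-\ol{\tau_k(\rho)\Div u}\,\big).
\]
Both $\tau_k$ and $s^\gamma$ are nondecreasing, so their covariance under $Y$ is nonnegative. By \eqref{flux}, this means $\ol{\tau_k(\rho)\Div u}\ge\ol{\tau_k}\Div u$. Since $0\le T_{1/k}\le2/k$, we deduce
\[
\iint_Qd_k\le C\|\tau_k(\rho)-\ol{\tau_k}\|_{L^2(Q)}\le C\|T_k(\rho)-w_k\|_{L^2(Q)}+\frac Ck .
\]
The difference $T_k(\rho)-w_k$ tends to zero in $L^1$ and is bounded in $L^{\gamma+1}$ by \eqref{osc}. So it tends to zero in $L^2$. By monotonicity, $d_k=0$ almost everywhere for every $k$.

Where $\rho>0$, some $L_k$ is strictly convex near $\rho$, and equality in Jensen's inequality forces $Y=\delta_\rho$. Where $\rho=0$ the same conclusion is immediate. Hence $\ol P=\rho^\gamma$.

Finally, \eqref{energy} follows from the energy inequalities of the approximations, by the weak lower semicontinuity of the integrals of $|m|^2/\rho$, $\rho^\gamma$ and $S:\nabla u$. Theorem \ref{main} is proved. \qed

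\section{Appendix: the approximate solutions}

Fix $\beta>\max\{\gamma,15\}$. We use the following standard result.

\begin{proposition}\label{approx}
Let $\delta>0$. Suppose that $\rho_0$ is smooth, positive and constant near $\partial\Omega$, and that $m_0\in C_c^\infty(\Omega)$. Then \eqref{ns} with $P=\rho^\gamma+\delta\rho^\beta$ has a solution satisfying \eqref{ren} and \eqref{mom}. It satisfies \eqref{energy} with $\delta\rho^\beta/(\beta-1)$ added to the energy density on both sides. If $\Omega$ and the data are axially symmetric, the solution can be chosen axially symmetric.
\end{proposition}

This is the artificial pressure level of the construction in \cite{FNP}; see also \cite[Chapter 7]{NS}. For fixed $\delta$ the relevant growth exponent is $\beta$, so the condition $\gamma>3/2$ is not needed. Indeed, this pressure law belongs to the class treated in \cite{F}.

To see that symmetry is preserved, recall the construction. One adds $\eps\Delta\rho$ to the continuity equation, with Neumann conditions, and adds $\eps(\nabla\rho\cdot\nabla)u$ to the left side of the momentum equation. The momentum equation is solved by Galerkin's method, and weak limits are taken. Choose the Galerkin spaces to be sums of full eigenspaces of the Dirichlet Laplacian on vector fields. The Galerkin problem is then invariant under rotations about the axis. Its solution is unique and hence symmetric, and so are the weak limits.

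Now let $(\rho_0,m_0)$ be arbitrary data of finite energy. Choose $0\le\tilde\rho_n\in C_c^\infty(\Omega)$ converging to $\rho_0$ in $L^\gamma$. Choose $v_n\in C_c^\infty(\Omega)$ converging to $m_0/\sqrt{\rho_0}$ in $L^2$. In the symmetric case, average both over rotations. Put
\[
\rho_{0,n}=\tilde\rho_n+1/n,\qquad m_{0,n}=\sqrt{\rho_{0,n}}\,v_n ,
\]
and take $\delta_n\to0$ so fast that $\delta_n\int\rho_{0,n}^\beta\to0$. Then $\rho_{0,n}\to\rho_0$ in $L^\gamma$, $m_{0,n}\to m_0$ in $L^1$, and the initial energies tend to $E_0$. Proposition \ref{approx} provides the sequence used in Section 4. Since $\int S:\nabla u\ge\mu\int|\nabla u|^2$ on $H^1_0$, this sequence satisfies \eqref{E} uniformly.

\end{document}
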